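\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bH}{\mathbf H}

\title[Amenable quasi-regular subalgebras]{On amenable quasi-regular subalgebras and the amenable radical of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

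\begin{abstract}
Let $G$ be a finitely generated linear group over any field. We prove that every amenable quasi-regular von Neumann subalgebra of $L(G)$ intertwines into the algebra of the amenable radical of $G$. The same holds, relative to the coefficient algebra, in every tracial crossed product by $G$. No approximation property of $G$ is assumed. As a corollary, $L(SL_n(\Z))$ has no diffuse amenable quasi-regular subalgebra, and every amenable quasi-regular subalgebra of $L(\Z^n\rtimes SL_n(\Z))$ intertwines into $L(\Z^n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group with amenable radical $G_a$. The von Neumann subalgebras of $L(G)$ that are invariant under conjugation by $G$ are now understood for many groups \cite{ab,kp,aj,cds}. Jiang and Liu \cite{jliu} listed them for $\Z^2\rtimes SL_2(\Z)$, and Jiang and Li \cite{jli} did so for $\Z^n\rtimes SL_n(\Z)$. One ingredient of \cite{jliu} is the theorem of Amrutam, Hartman and Oppelmayer \cite{aho} that every amenable invariant subalgebra lies in $L(G_a)$. One of its stated motivations is that invariant subalgebras are regular, so that they serve as a test case for the problem of finding the Cartan subalgebras of algebras such as $L(SL_3(\Z))$; see \cite{ioana}.

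Invariance refers to the chosen group basis. The corresponding intrinsic notions are regularity and, more generally, quasi-regularity. A subalgebra $A\subseteq M$ is \emph{quasi-regular} if the elements $x\in M$ for which there are finitely many $x_i\in M$ with $Ax\subseteq\sum x_iA$ and $xA\subseteq\sum Ax_i$ are weakly dense in $M$. Examples include Cartan subalgebras, algebras of commensurated subgroups, fixed point algebras of minimal actions of compact groups, and symmetric enveloping inclusions of subfactors \cite{popa99,psv}. A quasi-regular subfactor may have no normalizing unitaries other than its own.

It is natural to ask whether the amenable radical controls all amenable quasi-regular subalgebras. For free groups, free entropy shows that there are no diffuse ones \cite{voi,hayes}. For regular subalgebras, the main method is that of Ozawa--Popa \cite{op}, Ozawa \cite{ozawa} and Popa--Vaes \cite{pv1,pv2}, extended to stable normalizers in \cite{bhv}. It requires weak amenability, which fails for $SL_n(\Z)$ with $n\geq3$. For finitely generated subgroups of $GL_d(\overline{\mathbb Q})$ with trivial solvable radical, Boutonnet, Ioana and Peterson \cite{bip} excluded the Cartan subalgebras of $L(G)$ that are weakly compact. We answer the question for all finitely generated linear groups, with arbitrary coefficients. Below, $\prec_M$ denotes Popa's intertwining relation.

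\begin{thm}\label{thm}
Let $G$ be a subgroup of a finitely generated linear group over any field. Let $G\curvearrowright(Q,\tau)$ be a trace preserving action on a tracial von Neumann algebra with separable predual, and put $M=Q\rtimes G$. If a quasi-regular von Neumann subalgebra $A\subseteq M$ is amenable, or just amenable relative to $Q$, then
\[A\prec_M Q\rtimes G_a.\]
\end{thm}

Containment cannot be expected, since the hypotheses are stable under unitary conjugation. We know of no earlier result of this kind for quasi-regular subalgebras associated with a lattice in a simple Lie group of higher rank.

\begin{cor}\label{cor}
Let $G$ be as in Theorem \ref{thm}.
\begin{enumerate}
\item $L(G)$ has a diffuse amenable quasi-regular subalgebra if and only if $G_a$ is infinite.
\item If $G_a$ is finite and $L(G)\cong L(\Lambda)$ for some group $\Lambda$, then $\Lambda$ has no infinite amenable commensurated subgroup.
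\item If $G_a$ is finite and $G\curvearrowright(X,\mu)$ is probability measure preserving, then every amenable quasi-regular subalgebra of $L^\infty(X)\rtimes G$ intertwines into $L^\infty(X)$. If the action is free and ergodic, then $L^\infty(X)$ is the only Cartan subalgebra up to unitary conjugacy.
\end{enumerate}
\end{cor}

Part (3) applies to $L(\Z^n\rtimes SL_n(\Z))=L^\infty(\mathbb T^n)\rtimes SL_n(\Z)$. Its last sentence, for this action and $n\geq3$, is a question in \cite{popa13}.

Let us comment on the proof. We show that a linear group with semisimple Zariski closure has random \emph{markers} $\gamma$: outside exponentially unlikely cases, the product $g\gamma h$ determines $g$ up to polynomially many choices. This is a generic form of Haagerup's inequality \cite{haa79}. Its proof uses Schottky sets as in \cite{ams,gouezel}, and valuations on finitely generated rings as in \cite{as,ghw}.

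Quasi-regularity allows us to insert markers into a Fourier expansion at an exponential cost. A majority polynomial, borrowed from error reduction in complexity theory \cite{bnrw}, keeps the errors from accumulating. A spectral radius argument as in \cite{chh}, carried out in the standard form, then removes the losses. The use of norms in the standard form goes back to Haagerup's work on self-polar forms; see \cite{bmo}. The outcome replaces the relative weak compactness of \cite{pv1}. To treat bimodules that do not come from unitaries, we use frames that are bounded on both sides. The final step is a form of proper proximality \cite{bip}.

Section \ref{sec:prelim} contains the lemmas on von Neumann algebras and on linear groups. Theorem \ref{thm} and Corollary \ref{cor} are proved in Section \ref{sec:proof}, and Section \ref{sec:remarks} collects remarks and questions. All tracial von Neumann algebras have separable predual, subalgebras are unital, and inner products are linear in the first variable.

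\section{Preliminaries}\label{sec:prelim}

\subsection{Graded algebras}
We say that $(M,\tau)$ is \emph{$\Gamma$-graded over $B$} if it is generated by $B$ and unitaries $(u_g)_{g\in\Gamma}$ normalizing $B$, with $u_e=1$, $u_gu_h\in Bu_{gh}$ and $E_B(u_g)=0$ for $g\neq e$. Put $M_0=\sum_gBu_g$. For $Y\subseteq\Gamma$, let $P_Y\in\langle M,e_B\rangle$ be the projection of $L^2(M)$ onto the closed span of $\bigcup_{g\in Y}Bu_g$. We write $y_Y=P_Yy$ and $y_g=P_{\{g\}}y$.

By Popa's criterion \cite[Section 2]{popa06}, $A\prec_MB$ holds if and only if no sequence $a_n\in\mathcal U(A)$ satisfies $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$. In particular, it holds if $\inf_{a\in\mathcal U(A)}\|P_Ya\|_2>0$ for some finite $Y$.

The algebra $A$ is \emph{amenable relative to $B$} if $E_A$ extends to a conditional expectation $\langle M,e_B\rangle\to A$ \cite[Theorem 2.1]{op}. This holds if $A$ is amenable, and it is preserved when $B$ is enlarged.

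\begin{lem}\label{lem:psi}
If $A$ is amenable relative to $B$, there is a unital positive map $\ell^\infty(\Gamma)\to\langle M,e_A\rangle$, written $1_Y\mapsto\Psi_Y$, such that $y\Psi_Y=\Psi_{gY}y$ for $y\in Bu_g$.
\end{lem}

\begin{proof}
Compose the expectation with $\tau$. The GNS space of this state is a $\langle M,e_B\rangle$-$A$-bimodule containing $L^2(M)$ as an $M$-$A$-subbimodule. Let $\Psi_Y$ be the compression of $P_Y$ to $L^2(M)$.
\end{proof}

The operators $\Psi_Y$ act on every space $L^2(M)\otimes_A\mathcal K$. If finitely many sets $Y_g$ satisfy $\sum_g1_{Y_g}\leq D$, then $\sum_g\Psi_{Y_g}^2\leq D$, and so
\begin{equation}\label{eq:overlap}
\Big\|\sum_g\Psi_{Y_g}\zeta_g\Big\|^2\leq D\sum_g\|\zeta_g\|^2 .
\end{equation}

\subsection{Standard forms}
Let $N$ be a von Neumann algebra with separable predual, in standard form on $L^2(N)$ with conjugation $J$ \cite{haa75}. Write $x^J=JxJ$. Each normal positive functional $\varphi$ has a unique vector $\eta_\varphi$ in the positive cone, and $\|\eta_\varphi-\eta_{\varphi'}\|^2\leq\|\varphi-\varphi'\|$. A unitary $u\in N$ with $\varphi\circ\operatorname{Ad}u=\varphi$ satisfies $uu^J\eta_\varphi=\eta_\varphi$. The next lemma is a case of the maximality of geometric means \cite{pw}.

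\begin{lem}\label{lem:gm}
Let $f$ be a linear functional on a weakly dense unital $*$-subalgebra of $N$. If $|f(x)|^2\leq\alpha\,\varphi(x^*x)$ and $|f(x)|^2\leq\beta\,\varphi(xx^*)$ for all $x$, then
\[|f(x)|^2\leq(\alpha\beta)^{1/2}\langle xx^J\eta_\varphi,\eta_\varphi\rangle .\]
\end{lem}

\begin{proof}
By continuity we may take $\varphi$ faithful, with modular operator $\Delta$. Put $\eta=\eta_\varphi$. The vectors $x\eta$ form a core for $\Delta^{1/2}$. We can write $f(x)=\langle x\eta,\zeta\rangle=\langle\Delta^{1/2}x\eta,\zeta'\rangle$ with $\|\zeta\|^2\leq\alpha$ and $\|\zeta'\|^2\leq\beta$. Then $\zeta=\Delta^{1/2}\zeta'$, so $\|\Delta^{1/4}\zeta'\|^2\leq(\alpha\beta)^{1/2}$. Finally, $f(x)=\langle\Delta^{1/4}x\eta,\Delta^{1/4}\zeta'\rangle$ and $\|\Delta^{1/4}x\eta\|^2=\langle xx^J\eta,\eta\rangle$.
\end{proof}

\subsection{Quasi-regular inclusions}
Let $A\subseteq M$ be quasi-regular. We refer to \cite{ap} for modules and their bases. Let $\Tr$ and $\Tr'$ be the canonical traces on the commutants of the right and the left action of $A$ on $L^2(M)$, respectively. The intersection $\cP$ of these commutants is the algebra of $A$-bimodular operators. Both traces are semifinite on $\cP$, by quasi-regularity. Hence $\Tr=\Tr'(\delta\,\cdot)$ on $\cP$, where $\delta$ is positive, nonsingular and affiliated with the center of $\cP$.

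For $z\in L^2(M)$, define positive integrable operators $\theta_z$ and $\theta'_z$ by $\Tr(\theta_zT)=\langle Tz,z\rangle$ and $\Tr'(\theta'_zT)=\langle Tz,z\rangle$, with $T$ in the respective commutant. For $z\in M$ we have $\theta_z(y)=zE_A(z^*y)$ and $\theta'_z(y)=E_A(yz^*)z$. Thus, for a finite family in $M$,
\begin{equation}\label{eq:gram}
\Big\|\sum\theta_{z_k}\Big\|=\big\|[E_A(z_k^*z_l)]\big\|,\qquad
\Big\|\sum\theta'_{z_k}\Big\|=\big\|[E_A(z_kz_l^*)]\big\|.
\end{equation}
Let $p\in\cP$ be a projection with $\Tr(p)<\infty$, and let $(w_i)$ be an orthonormal basis of the right $A$-module $pL^2(M)$. Then $\sum\theta_{w_i}=p$. The element $\sum w_iw_i^*\in L^1(M)$ is independent of the basis, so it commutes with $A$. The same facts hold on the other side.

A \emph{factorization} of $w\in M$ is a triple $(\cL,v,m)$ of the following kind. The space $\cL$ is a separable $A$-bimodule, $v\in\cL$ satisfies $\|av\|\leq\|a\|_2$ for $a\in A$, and $m:L^2(M)\otimes_A\cL\to L^2(M)$ is a bounded $M$-$A$-bimodular map with $m(\zeta\otimes v)=\zeta w$ for all $\zeta$. Factorizations of $w$ and $w'$ give the factorization $(\cL\otimes_A\cL',v\otimes v',m'(m\otimes1))$ of $ww'$.

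\begin{lem}\label{lem:fact}
Every unitary of $M$ is a $\|\cdot\|_2$-limit of contractions $w$ such that $w$ and $w^*$ have factorizations.
\end{lem}

\begin{proof}
The elements with a factorization form an algebra, as one sees from direct sums and tensor products. It contains $A'\cap M$, by taking $\cL=L^2(A)$.

Let $x$ be a contraction that quasi-normalizes $A$, and let $(v_l)$ be an orthonormal basis of the left $A$-module $\cL=\overline{AxA}$. Let $q_n\in A'\cap M$ be the spectral projection of $\sum v_l^*v_l$ for $[0,n]$. The map $m(\sum\zeta_l\otimes v_l)=\sum\zeta_lv_lq_n$ has norm at most $\sqrt n$, and $(\cL,x,m)$ is a factorization of $xq_n$. Define $q_n'$ in the same way from $x^*$. Then $q_n'xq_n$ and its adjoint have factorizations, and $q_n'xq_n\to x$. Now apply Kaplansky's theorem.
\end{proof}

\begin{lem}\label{lem:frame}
Let $p\in\cP$ be a projection with $\Tr(p)<\infty$ and $\lambda p\leq\delta p\leq(1+\varepsilon)\lambda p$, where $\lambda,\varepsilon>0$. There are finite families $(z_k)$ in $M$ for which $\Phi=\sum\theta_{z_k}$ and $\Phi'=\sum\theta'_{z_k}$ satisfy
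\[\Phi\leq1,\qquad\Phi'\leq(1+2\varepsilon)\lambda,\]
and for which $\|\Phi-p\|_{1,\Tr}$ and $\|\Phi'-\delta p\|_{1,\Tr'}$ are arbitrarily small.
\end{lem}

\begin{proof}
Take a right basis $(w_i)$ of $pL^2(M)$. Let $q\in A'\cap M$ be the spectral projection of $\sum w_iw_i^*$ for $[0,n]$, with $n$ large. Then take $\sigma>0$ small, with $n\sigma\leq\varepsilon\lambda$.

For $T\in\cP$ we have $\sum\langle Tw_i,w_i\rangle=\Tr'(\delta pT)$. So the $\Tr'$-preserving expectation onto $\cP$ sends $\sum\theta'_{w_i}$ to $\delta p$. This expectation is a limit in $L^1$ of averages over right multiplications by unitaries of $A$. Hence there are $a_j\in\mathcal U(A)$ and convex weights $c_j$ such that the vectors $v_{ij}=c_j^{1/2}w_ia_j$ satisfy
\[\sum\theta_{v_{ij}}=p,\qquad\Big\|\sum\theta'_{v_{ij}}-\delta p\Big\|_{1,\Tr'}\leq\sigma^2 .\]
Write the positive part of $\sum\theta'_{v_{ij}}-\delta p$ as $\sum_m\theta'_{f_m}$, with $f_m\in pL^2(M)$ and $\sum\|f_m\|_2^2\leq\sigma^2$. Let $e\in A$ be the spectral projection of $\sum E_A(f_m^*f_m)$ for $[0,\sigma]$. Then $\tau(1-e)\leq\sigma$.

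Let $(z_k)$ be a large finite subfamily of $(qv_{ij}e)$. These elements lie in $M$, and $\Phi\leq qpq\leq1$. Multiplication by $q$ on the left and by $e$ on the right commutes with the left action of $A$. Therefore $\Phi'\leq(1+\varepsilon)\lambda+\sum_m\theta'_{qf_me}$. Expand $f_me=\sum_iw_ia_{im}$, so that $\sum_{i,m}a_{im}^*a_{im}\leq\sigma$. For $y\in M$,
\[\sum_m\langle\theta'_{qf_me}y,y\rangle\leq\sum_m\Big\|\sum_iqw_ia_{im}y^*\Big\|_2^2\leq n\sigma\|y\|_2^2 .\]
This gives the bound on $\Phi'$.

Finally, $\sum\|qv_{ij}e-v_{ij}\|_2^2$ is small if $n$ is large and $\sigma$ is small. Here we use that $\sum E_A(v_{ij}^*v_{ij})$ is an average of unitary conjugates of one element of $L^1(A)$, hence is uniformly integrable. The sums $\sum\theta_z$ and $\sum\theta'_z$ depend continuously, in $L^1$, on a square summable family $(z)$. The last assertion follows.
\end{proof}

\subsection{Two properties of linear groups}

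\begin{defn}
A countable group $\Gamma$ has \emph{property} (M) if the following data exist for every $\kappa\in(0,1)$. There is a finite alphabet $F$ with a fixed point free involution $s\mapsto s^{-1}$, and there are $\gamma_s\in\Gamma$ with $\gamma_{s^{-1}}=\gamma_s^{-1}$. For every word $\bs=(s_1,\dots,s_k)$, $k\geq1$, there are sets $U_\bs,V_\bs\subseteq\Gamma$. Writing $\gamma_\bs=\gamma_{s_1}\cdots\gamma_{s_k}$, we require:
\begin{itemize}
\item[(M1)] There is $C$ such that for all $g\in\Gamma$ and $k\geq1$, and $\bs$ uniform in $F^k$, both $\mathbb P(g\notin U_\bs)$ and $\mathbb P(g\notin V_\bs)$ are at most $C\kappa^k$.
\item[(M2)] For every finite $E\subseteq\Gamma$ there is $C_E$ such that for all $n,k\geq1$ and $\bs\in F^k$,
\[\sum_{g\in U_\bs\cap E^n}1_{g\gamma_\bs V_\bs}\leq(n+k)^{C_E}.\]
\end{itemize}
The group has \emph{property} (P) if the following holds. Let $m$ be a Borel probability measure on the Stone--\v Cech compactification $\beta\Gamma$, with $m(gY)=m(Y)$ for all $g\in\Gamma$ and all Borel sets $Y$ invariant under right translations. Then $m(\Gamma)=1$.
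\end{defn}

\begin{prop}\label{prop:linear}
Let $R$ be a finitely generated domain with fraction field $K$. Let $\bH\subseteq GL_{d_0}$ be a nontrivial connected split semisimple adjoint $K$-group. Suppose that $\Gamma$ has a finite index subgroup $\Gamma_0$ which is a Zariski dense subgroup of $\bH$ contained in $GL_{d_0}(R)$. Then $\Gamma$ has properties {\rm(M)} and {\rm(P)}.
\end{prop}

\begin{proof}
Fix a Borel subgroup $\mathbf B=\mathbf T\mathbf N$. Let $W$ be the irreducible representation whose highest weight $\chi$ is the sum of the positive roots. It is faithful on $\bH(K)$. Let $d=\dim W$ and let $w_0$ be a highest weight vector. After enlarging $R$ inside $K$, we may assume that $\Gamma_0$ has entries in $R$ in a weight basis of $W$.

\smallskip\noindent\textbf{Step 1: places.}
By Noether normalization, $R$ is integral over $R_0=\mathbb F_p[t_1,\dots,t_l]$ or, after inverting an integer $n_0$, over $R_0=\Z[1/n_0][t_1,\dots,t_l]$. Let $\cV_0$ consist of all extensions to $K$ of the absolute value $e^{\deg}$ (if $l>0$) and, in characteristic zero, of the $p$-adic Gauss norms for $p\mid n_0$. This is a finite set of discrete absolute values.

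In characteristic zero, choose a ball in $\mathbb C^l$ on which the conjugates of a primitive element of $K$ over $\mathbb Q(t_1,\dots,t_l)$ are holomorphic functions. Let $O$ be the set of points of this ball with algebraically independent coordinates. It is a Baire space. Each $z\in O$ gives finitely many embeddings $K\to\mathbb C$, which we call branches and which depend continuously on $z$. For $Z\subseteq O$, let $\cV(Z)$ be the family of the resulting absolute values. In positive characteristic, let $O$ be a point and $\cV(Z)=\emptyset$. We call all these absolute values \emph{places}. They have the following property.

\begin{itemize}
\item[($*$)] Let $C>0$, and let $O_1$ be dense in a nonempty open subset of $O$. There is a finite $Z\subseteq O_1$ such that, for every $C'$, only finitely many $x\in R$ have $|x|_v\leq C$ for $v\in\cV_0$ and $|x|_v\leq C'$ for $v\in\cV(Z)$.
\end{itemize}
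Indeed, the characteristic polynomial of $x$ has coefficients in $R_0$. The bounds on $\cV_0$ bound their degrees and denominators, which suffices in positive characteristic. In characteristic zero, choose $Z$ so that polynomials of this degree are determined by their values on $Z$. The bounds on $\cV(Z)$ then leave finitely many characteristic polynomials.

Let $K_v$ be the completion at $v\in\cV_0$, and let $K_v=\mathbb C$ at the other places. We use the Iwasawa and Cartan decompositions
\[\bH(K_v)=\mathcal K\,\mathbf B(K_v)=\mathcal K\,T^+\mathcal K,\]
where $\mathcal K$ is a bounded subgroup and $T^+$ consists of the $t\in\mathbf T(K_v)$ with $|\alpha(t)|\geq1$ for all simple roots $\alpha$; see \cite[4.4]{bt} for the discrete case. Vectors carry the sup norm and matrices the operator norm. Let $\sigma_r(a)$ be the distance from a matrix $a$ to the matrices of rank less than $r$.

\smallskip\noindent\textbf{Step 2: general position.}
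By Burnside's theorem, no hyperplane of $\operatorname{End}(W)$ contains $\bH$. Since $\bH$ is irreducible and $\Gamma_0$ is dense, there are arbitrarily long sequences $(x_i)$ in $\Gamma_0$ such that any $d^2$ of the $x_i$, and any $d^2$ of the $x_i^{-1}$, span $\operatorname{End}(W)$. Call such a finite sequence a \emph{pool}. Expressing matrix units in these bases, we find $c>0$ with the following property. For any matrix $a$, any matrix or vector $b$, and either sign,
\begin{equation}\label{eq:pool}
\|ax_i^{\pm1}b\|\geq c\|a\|\|b\|\quad\text{for all but at most $d^2$ indices $i$.}
\end{equation}
The constant depends on the pool and on the place, locally uniformly on $O$. The same holds for every irreducible highest weight representation.

\smallskip\noindent\textbf{Step 3: a Schottky set.}
For $v\in\cV_0$, let $r_v\leq d$ be the largest $r$ such that $\|g\|/\sigma_r(g)$ is bounded on $\Gamma_0$. Treat the branches one after the other. For each, take the largest $r$ for which this bound holds uniformly over some nonempty open subset of $O$, and replace $O$ by that subset. We obtain $C_0\geq1$ with
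\begin{equation}\label{eq:conformal}
\|g\|\leq C_0\,\sigma_{r_v}(g)\qquad(g\in\Gamma_0,\ v\in\cV_0\cup\cV(O)).
\end{equation}
By maximality and Baire's theorem, there is $z_0\in O$ such that $\inf_g\sigma_{r_v+1}(g)/\|g\|=0$ at each place of the finite set $\mathcal W=\cV_0\cup\cV(\{z_0\})$.

We claim that a single $\gamma\in\Gamma_0$ can make all the ratios $\sigma_{r_v+1}(\gamma^{\pm1})/\|\gamma^{\pm1}\|$, $v\in\mathcal W$, arbitrarily small. Each ratio can be made small separately. Given $\gamma_1$ and $\gamma_2$, \eqref{eq:pool} provides $x$ in a fixed pool with $\|(\gamma_1x\gamma_2)^{\pm1}\|\geq c\|\gamma_1^{\pm1}\|\|\gamma_2^{\pm1}\|$ on $\mathcal W$. Each ratio for $\gamma_1x\gamma_2$ is then at most a constant times the smaller of the ratios for $\gamma_1$ and $\gamma_2$. The claim follows by induction.

Given $\kappa$, choose $q$ with $2(2q)^{-1/4}\leq\kappa$ and $2d^2/(2q-1)\leq\kappa^4$. Fix a pool which is long in terms of $q$, $d$ and $|\mathcal W|$. Given $\gamma$, use \eqref{eq:pool} to select distinct members $x_1,\dots,x_{2q}$, one at a time, so that
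\[\|\gamma^{e_1}x_i^{e_2}x_j^{e_3}\gamma^{e_4}\|\geq c\|\gamma^{e_1}\|\|\gamma^{e_4}\|\]
on $\mathcal W$, for all $i\neq j$ and all signs $e_1,\dots,e_4$. Let $F$ consist of $q$ letters representing the elements $x_{2i-1}\gamma x_{2i}$, and of their formal inverses. We write $s$ for $\gamma_s$. There is $c_1\in(0,1)$, depending on the pool but not on $\gamma$, such that on $\mathcal W$:
\begin{itemize}
\item[(a)] $\|st\|\geq c_1\|s\|\|t\|$ for all letters $s,t$ with $t\neq s^{-1}$;
\item[(b)] for any $a$, each of the inequalities $\|as\|\geq c_1\|a\|\|s\|$ and $\|sa\|\geq c_1\|s\|\|a\|$ fails for at most $2d^2$ letters. In the second one, $a$ may be a vector.
\end{itemize}
We take $c_1$ small enough to leave a factor $2$ to spare. Put $c_2=c_1/(2C_0)$ and $\varepsilon=c_2^2/(12C_0)$. Choose $\gamma$ so that $\sigma_{r_v+1}(s)<\varepsilon\|s\|$ on $\mathcal W$ for all $s\in F$. By continuity, this inequality, (a) and (b) also hold on $\cV(O_1)$ for a neighborhood $O_1$ of $z_0$.

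At all these places, for $g\in\Gamma_0$, $s\in F$ and a vector or matrix $y$,
\begin{equation}\label{eq:chain}
\|gsy\|\geq\frac{\|gs\|\|sy\|}{C_0\|s\|}-6\varepsilon\|g\|\|s\|\|y\|.
\end{equation}
It suffices to treat vectors, and we may rescale so that $\|g\|=\|s\|=\|y\|=1$. Take $s'$ of rank at most $r_v$ with $\|s-s'\|\leq\varepsilon$, and put $y'=s'y$. If $y'=0$, the right side is negative. Otherwise, a perturbation $g'$ of $g$ with $\|g-g'\|=\|gy'\|/\|y'\|$ kills $y'$, and $g's'$ has rank less than $r_v$. By \eqref{eq:conformal},
\[\|gs\|/C_0\leq\sigma_{r_v}(gs)\leq\varepsilon+(1+\varepsilon)\|gy'\|/\|y'\|.\]
Since $\|y'-sy\|\leq\varepsilon$, this gives \eqref{eq:chain}.

Call a pair $(a,b)$ \emph{aligned} at $v$ if $\|ab\|\geq c_2\|a\|\|b\|$. From (a) and \eqref{eq:chain} we get, for $t\neq s^{-1}$:
\begin{itemize}
\item[(c)] if $(g,s)$ is aligned, so is $(gs,t)$, and if $(s,y)$ is aligned, so is $(t,sy)$;
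\item[(d)] if $(g,s)$ and $(s,y)$ are aligned, then $\|gsy\|\geq6\varepsilon\|g\|\|sy\|$.
\end{itemize}

\smallskip\noindent\textbf{Step 4: recovering a factor.}
Fix a place $v$. Consider pairs $g,y\in\bH(K_v)$ with
\begin{equation}\label{eq:generic}
\|gyw_0\|\geq6\varepsilon\|g\|\|yw_0\|.
\end{equation}
Fix an Iwasawa decomposition $x=k(x)b(x)$ for each $x\in\bH(K_v)$. Then $g=k(gy)\,tn\,k(y)^{-1}$ with $t\in\mathbf T(K_v)$ and $n\in\mathbf N(K_v)$. By \eqref{eq:generic}, $\|tn\|$ is at most a constant times $|\chi(t)|$. Let $f$ be the coordinate functional of $w_0$. Since $f\circ tn=\chi(t)f\circ n$, the functional $f\circ n$ is bounded.

As $\chi$ is regular, $x\mapsto[f\circ x]$ defines an injective morphism $\mathbf B^-\backslash\bH\to\mathbb P(W^*)$, where $\mathbf B^-$ is the opposite Borel subgroup. This morphism is projective, hence finite. The preimage of the chart of functionals not vanishing at $w_0$ is the big cell $\mathbf N$. So the entries of $n$ are integral over the coordinates of $f\circ n$, and $n$ is bounded.

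Let $\ell_v(g,y)\in\Z^d$ list the integer parts of the numbers $\log|t_{ii}|$. Its size is $O(1+\log\|g\|+\log\|g^{-1}\|)$. Suppose that $(g',y')$ also satisfies \eqref{eq:generic}, with $g'y'=gy$ and $\ell_v(g',y')=\ell_v(g,y)$. Then $g^{-1}g'=k(y)n^{-1}t^{-1}t'n'k(y')^{-1}$. Hence $\|g^{-1}g'\|\leq C_v$ for a constant $C_v$.

\smallskip\noindent\textbf{Step 5: property (M).}
Apply ($*$) to $O_1$ with $C=\max_{v\in\cV_0}C_v$, and put $\cV=\cV_0\cup\cV(Z)$. Only finitely many $g\in\Gamma_0$ have $\|g\|_v\leq C_v$ for all $v\in\cV$.

Let $t_1\cdots t_\ell$ be the free reduction of $\bs\in F^k$. If $\ell<k/2$, let $U_\bs$ and $V_\bs$ be empty. Otherwise put $m=\lceil\ell/2\rceil$ and
\begin{align*}
U_\bs&=\{g\in\Gamma_0:(gt_1\cdots t_{m-1},\,t_m)\text{ is aligned at all }v\in\cV\},\\
V_\bs&=\{h\in\Gamma_0:(t_m,\,t_{m+1}\cdots t_\ell hw_0)\text{ is aligned at all }v\in\cV\}.
\end{align*}
The event $\ell<k/2$ needs more than $k/4$ cancellations, so its probability is at most $2^k(2q)^{-k/4}\leq\kappa^k$. Given $\ell$, the reduced word is uniform. If $g$ fails the condition at $v$, then by (c) none of the pairs $(gt_1\cdots t_{i-1},t_i)$, $i\leq m$, is aligned at $v$. By (b), this has probability at most $(2d^2/(2q-1))^m\leq\kappa^k$. The same argument, read from the right, applies to $V_\bs$. Thus (M1) holds for $\Gamma_0$ with $C=|\cV|+1$.

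For $g\in U_\bs$ and $h\in V_\bs$, the pair $(gt_1\cdots t_{m-1},\,t_m\cdots t_\ell h)$ satisfies \eqref{eq:generic} on $\cV$, by (d). If $g\in E^n$, the vectors $\ell_v$ take polynomially many values in $n+k$. By Step 4, these vectors and the product $g\gamma_\bs h$ determine $g$ up to boundedly many choices. This is (M2) for $\Gamma_0$.

For $\Gamma$, choose transversals with $\Gamma=T\Gamma_0=\Gamma_0T'$, and use the sets $TU_\bs$ and $V_\bs T'$. If $tg_0\in E^n$ with $t\in T$, then $g_0$ is a product of $n+1$ elements of a fixed finite subset of $\Gamma_0$. So both conditions persist.

\smallskip\noindent\textbf{Step 6: property (P).}
Write $h\in\Gamma$ as $h_0t$ with $h_0\in\Gamma_0$ and $t\in T'$. For a simple root $\alpha$, let $W_\alpha$ be an irreducible representation whose highest weight is a positive multiple of the fundamental weight of $\alpha$. Let $Y_{v,\alpha}\subseteq\beta\Gamma$ be the closed set of ultrafilters along which $\sigma_2(h_0)/\|h_0\|\to0$ in $W_\alpha$ at $v$. It is invariant under $\Gamma_0$ on the left and $\Gamma$ on the right.

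If $h_0\in\mathcal Ka\mathcal K$ with $a\in T^+$, this ratio is $O(|\alpha(a)|^{-1})$. So $h_0$ is bounded at $v$ along any ultrafilter outside $\bigcup_\alpha Y_{v,\alpha}$. Let $v$ range over $\cV_0\cup\cV(O_2)$, with $O_2\subseteq O$ countable and dense. By ($*$), these countably many sets cover $\beta\Gamma\setminus\Gamma$. It remains to show that $m(Y)=0$ for each nonempty $Y=Y_{v,\alpha}$.

Work in $W_\alpha$, of dimension $d'$. As $Y\neq\emptyset$, the numbers $\|\gamma\|\|\gamma^{-1}\|$, $\gamma\in\Gamma_0$, are unbounded. For $c>0$ and $s\in\Gamma_0$, let $Y(s)$ be the set of ultrafilters in $Y$ along which $\lim\|sh_0\|/\|h_0\|\geq c\|s\|$. This set is right invariant, because $h_0$ is asymptotically of rank one. If $\|s\|\|s^{-1}\|>c^{-2}$, then $sY(s)$ is disjoint from $Y(s^{-1})$, and hence
\[m(Y(s))+m(Y(s^{-1}))\leq m(Y).\]
Take a pool of length $n>2d'^2$ and put $s_i=x_i^{-1}\gamma x_i$. By \eqref{eq:pool}, there is $c$ independent of $\gamma$ such that each point of $Y$ lies in $Y(s_i)$ for at least $n-d'^2$ indices, and likewise in $Y(s_i^{-1})$. Choose $\gamma$ with $\|\gamma\|\|\gamma^{-1}\|$ large and sum over $i$. We get $2(n-d'^2)m(Y)\leq n\,m(Y)$, so $m(Y)=0$.
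\end{proof}

\section{Proof of Theorem \ref{thm} and Corollary \ref{cor}}\label{sec:proof}

Linearity enters only through Proposition \ref{prop:linear}. We state the operator algebraic part separately.

\begin{prop}\label{prop:main}
Let $\Gamma$ have properties {\rm(M)} and {\rm(P)}, and let $M$ be $\Gamma$-graded over $B$. If $A\subseteq M$ is quasi-regular and amenable relative to $B$, then $A\prec_MB$.
\end{prop}

\begin{proof}
\textbf{Step 1: two representations.}
Let $\cE=M*_A(A\mathbin{\bar\otimes}L(\Z))$, and let $h$ be the canonical generator of $L(\Z)$. Powers' argument \cite{powers} gives
\begin{equation}\label{eq:powers}
\Big\|\frac1m\sum_{i=1}^mh^{\pm i}zh^{\mp i}-E_A(z)\Big\|\longrightarrow0\qquad(z\in M).
\end{equation}
Indeed, let $e$ project $L^2(\cE)$ onto the reduced words that begin in $M\ominus A$. The projections $h^ieh^{-i}$ are mutually orthogonal, and $(1-e)z(1-e)=0$ if $E_A(z)=0$. For such $z$, the average has norm at most $2\|z\|/\sqrt m$.

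Let $\overline\cE$ be the complex conjugate algebra, and put $\fA=M_0\odot\overline\cE$. We write $y\bar z$ for $y\otimes\bar z$. This $*$-algebra is graded by $\fA_g=Bu_g\odot\overline\cE$, and the notation $x_g$, $x_Y$ extends to it. It acts on any $M$-$\cE$-bimodule, with $y\bar z$ acting as $\zeta\mapsto y\zeta z^*$.

The first representation is on $H=L^2(M)\otimes_AL^2(\cE)$. Let $N$ be the von Neumann algebra it generates. Put $\xi=1\otimes1$, and let $\eta\in L^2(N)$ be the positive vector of the state defined by $\xi$. This state is invariant under $\operatorname{Ad}\bar h$, and $a\bar a\xi=\xi$ for $a\in\mathcal U(A)$. Therefore
\begin{equation}\label{eq:eta}
\bar h\bar h^J\eta=\eta,\qquad a\bar a\eta=\eta\quad(a\in\mathcal U(A)).
\end{equation}

Apply (M) with $\kappa=1/243$. For $s\in F$, choose a unitary $u_s\in Bu_{\gamma_s}$, with $u_{s^{-1}}=u_s^*$. By Lemma \ref{lem:fact}, choose contractions $w_s$ with $w_{s^{-1}}=w_s^*$ and $\|w_s-u_s^*\|_2\leq1/32$, together with factorizations. Let $L\geq1$ bound the norms of their maps $m$. For $\bs\in F^k$, put $u_\bs=u_{s_1}\cdots u_{s_k}$ and $w_\bs=w_{s_k}\cdots w_{s_1}$. Then $w_\bs$ has a factorization $(\cL_\bs,v_\bs,m_\bs)$ with $\|m_\bs\|\leq L^k$.

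Put $\widetilde H=\bigoplus_\bs L^2(M)\otimes_A\cL_\bs\otimes_AL^2(\cE)$. The second representation of $\fA$ is $x\mapsto\sum_gx_g\otimes\lambda_g$ on $\widetilde H\otimes\ell^2(\Gamma)$. Its restriction to $M_0$ extends to a normal representation of $M$. Let $\widetilde N$ be the von Neumann algebra generated by $\fA$ in this representation.

The map $\mathrm{id}\otimes\tau$ is a faithful normal expectation from $\widetilde N$ onto the closure of $\fA_e$. Using a faithful normal state that factors through it, we get an orthogonal decomposition
\begin{equation}\label{eq:grading}
L^2(\widetilde N)=\bigoplus_{g\in\Gamma}L^2_g,\qquad\fA_gL^2_{g'}\subseteq L^2_{gg'},\qquad JL^2_g=L^2_{g^{-1}}.
\end{equation}
The last equality holds because the Tomita operator exchanges the summands $g$ and $g^{-1}$. In particular, $\ell^\infty(\Gamma)$ acts on $L^2(\widetilde N)$.

\smallskip\noindent\textbf{Step 2: comparison of norms.}
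A \emph{system} $\bx$ consists of finitely many $y_k\in M_0$, $z_{ik}\in\cE$ and scalars $t_i>0$, such that both matrices $[t_iz_{ik}]_{i,k}$ and $[t_i^{-1}z_{ik}^*]_{i,k}$ are contractions. Put $x_i=\sum_ky_k\bar z_{ik}$. In both representations,
\begin{equation}\label{eq:system}
\sum_it_i^2x_i^*x_i\leq\sum_ky_k^*y_k,\qquad\sum_it_i^{-2}x_ix_i^*\leq\sum_ky_ky_k^* .
\end{equation}
Call $\bx$ \emph{normalized} if both right sides are at most $1$. Let $Z(\bx)$ and $\widetilde Z(\bx)$ denote the operator $\sum_ix_ix_i^J$ on $L^2(N)$ and on $L^2(\widetilde N)$. They are contractions if $\bx$ is normalized.

Systems have direct sums, adjoints $(y_k^*,z_{ik}^*,t_i^{-1})$, and products $(y_ky'_{k'},z_{ik}z'_{i'k'},t_it'_{i'})$. The maps $Z$ and $\widetilde Z$ turn these operations into sums, adjoints and products. A product of normalized systems is normalized.

\smallskip\noindent\textbf{Claim 1.} \emph{There is $C_1$ such that, for every normalized system for which $Z$ and $\widetilde Z$ are self-adjoint,}
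\[1-\|\widetilde Z\|\leq C_1\big(1-\langle Z\eta,\eta\rangle\big).\]

\begin{proof}[Proof of Claim 1]
We will take $C_1\geq16$, so we may fix $\varepsilon$ with $1-\langle Z\eta,\eta\rangle<\varepsilon<1/16$. Let $E$ be a finite symmetric set containing the Fourier supports of the given system. Let $n$ be even and $j\geq1$. From now on $y_k,z_{ik},t_i,x_i$ refer to the $n$-th power of the system. The $y_k$ are supported in $E^n$, and $\sum\|y_k\|_2^2\leq1$. Put $D=(n+4j)^{C_E}$.

\emph{A vector made of markers.} The operator $S\zeta=|F|^{-1}\sum_su_s\zeta w_s$ is a self-adjoint contraction on $L^2(M)$, and $\|S1-1\|_2\leq1/32$. Consider the polynomial
\[q(t)=\sum_{i=j}^{2j}\binom{2j}{i}t^{2i}(1-t^2)^{2j-i}.\]
It is the probability of at least $j$ successes in $2j$ trials with success probability $t^2$. By Markov's inequality, $0\leq1-q(t)\leq\min(1,2(1-t^2))$ on $[-1,1]$. So $\psi=q(S)1$ satisfies $\|\psi\|_2\leq1$ and $\|\psi-1\|_2\leq1/8$. The monomials of $q$ have degrees between $2j$ and $4j$, and the absolute values of its coefficients sum to at most $9^j$. Thus
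\[\psi\otimes1=\sum_\bs c_\bs\alpha_\bs,\qquad\alpha_\bs=u_\bs w_\bs\otimes1\in H,\qquad\sum_\bs|c_\bs|\leq9^j .\]
The words here have lengths between $2j$ and $4j$, and the real number $c_\bs$ depends only on the length. Let $\mathbb E$ denote the average over independent words $\bs,\bt$, chosen with probabilities proportional to $|c_\bs|$ and $|c_\bt|$.

Let $\eta_\psi\in L^2(N)$ be the positive vector of the functional defined by $\psi\otimes1$. Then $\|\eta_\psi-\eta\|\leq1/2$. The spectral projection of $Z$ for $[1-16\varepsilon,1]$ sends $\eta$ to a vector of norm at least $3/4$. As $n$ is even, it follows that
\begin{equation}\label{eq:lower}
\langle Z^n\eta_\psi,\eta_\psi\rangle\geq\tfrac1{16}(1-16\varepsilon)^n .
\end{equation}

\emph{A sesquilinear form.} Let $I:L^2(N)\to H$ be the $N$-linear partial isometry with initial space $\overline{N\eta_\psi}$ that sends $\eta_\psi$ to $\psi\otimes1$. Put $\Theta_i=I(x_i^*)^JI^*\in N'$. By \eqref{eq:system},
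\begin{equation}\label{eq:theta}
\sum_it_i^{-2}\Theta_i^*\Theta_i\leq1,\qquad\sum_it_i^2\Theta_i\Theta_i^*\leq1 .
\end{equation}
For $Y\subseteq\Gamma$ and $\alpha,\alpha'\in H$, define
\[b_Y(\alpha,\alpha')=\sum_i\langle(x_i)_Y\alpha,\Theta_i\alpha'\rangle=\sum_i\langle\Theta_i^*\alpha,((x_i)_Y)^*\alpha'\rangle .\]
The left side of \eqref{eq:lower} equals $b_\Gamma(\psi\otimes1,\psi\otimes1)$. Hence it is at most $81^j\,\mathbb E|b_\Gamma(\alpha_\bs,\alpha_\bt)|$. Apply \eqref{eq:system} to the system with $(y_k)_Y$ in place of $y_k$. Together with \eqref{eq:theta}, this gives
\begin{align}
|b_Y(\alpha,\alpha')|^2&\leq\|\alpha'\|^2\sum_k\|(y_k)_Y\alpha\|^2,\label{eq:b1}\\
|b_Y(\alpha,\alpha')|^2&\leq\|\alpha\|^2\sum_k\|((y_k)_Y)^*\alpha'\|^2.\label{eq:b2}
\end{align}

\emph{Passing to generic position.} With $\Psi$ as in Lemma \ref{lem:psi}, put
\[Y=Y(\bs,\bt)=E^n\cap U_\bs\cap U_\bt^{-1},\qquad\beta_\bs=u_\bs(\Psi_{V_\bs}1)w_\bs\otimes1 .\]
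Note that $\|\beta_\bs\|\leq1$. By (M1) and the positivity of $\Psi$,
\[\mathbb E\sum_k\|y_k-(y_k)_Y\|_2^2\leq2C\kappa^{2j},\qquad
\mathbb E\|\alpha_\bs-\beta_\bs\|^2\leq\mathbb E\langle\Psi_{\Gamma\setminus V_\bs}1,1\rangle\leq C\kappa^{2j}.\]
For $y\in M_0$ we have $\|y\alpha_\bs\|\leq\|y\|_2$. By \eqref{eq:overlap} and (M2), we also have
\[\|y_Y\beta_\bs\|^2\leq\Big\|\sum_{g\in Y}\Psi_{g\gamma_\bs V_\bs}(y_gu_\bs)\Big\|_2^2\leq D\|y\|_2^2 .\]
Now split
\begin{align*}
b_\Gamma(\alpha_\bs,\alpha_\bt)={}&b_{\Gamma\setminus Y}(\alpha_\bs,\alpha_\bt)+b_Y(\alpha_\bs-\beta_\bs,\alpha_\bt)\\
&+b_Y(\beta_\bs,\alpha_\bt-\beta_\bt)+b_Y(\beta_\bs,\beta_\bt).
\end{align*}
Bound the first and third terms by \eqref{eq:b1}, and the second by \eqref{eq:b2}. We obtain
\begin{equation}\label{eq:error}
\mathbb E|b_\Gamma(\alpha_\bs,\alpha_\bt)-b_Y(\beta_\bs,\beta_\bt)|\leq4(CD)^{1/2}\kappa^j .
\end{equation}

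\emph{The generic term.} Put $\tilde\xi_\bs=u_\bs\otimes v_\bs\otimes1\in\widetilde H$, a vector of norm at most $1$. Then $\beta_\bs=(m_\bs\otimes1)\Psi_{\gamma_\bs V_\bs}\tilde\xi_\bs$, and $m_\bs\otimes1$ commutes with $\fA$. Let $\varphi$ be the sum of the functionals on $\widetilde N$ defined by $\tilde\xi_\bs\otimes\delta_e$ and $\tilde\xi_\bt\otimes\delta_e$. For every $x\in\fA$, \eqref{eq:overlap} and (M2) give
\[\|x_Y\beta_\bs\|^2\leq L^{8j}\Big\|\sum_{g\in Y}\Psi_{g\gamma_\bs V_\bs}x_g\tilde\xi_\bs\Big\|^2\leq DL^{8j}\varphi(x^*x).\]
Since $(x_Y)^*=(x^*)_{Y^{-1}}$ and $Y^{-1}\subseteq E^n\cap U_\bt$, we get in the same way $\|(x_Y)^*\beta_\bt\|^2\leq DL^{8j}\varphi(xx^*)$. So the functional $f_i(x)=\langle x_Y\beta_\bs,\Theta_i\beta_\bt\rangle$ factors through the second representation, and Lemma \ref{lem:gm} yields
\[|f_i(x_i)|^2\leq DL^{8j}\,\|t_i^{-1}\Theta_i\beta_\bt\|\,\|t_i\Theta_i^*\beta_\bs\|\,\langle x_ix_i^J\eta_\varphi,\eta_\varphi\rangle .\]
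Take square roots, sum over $i$, and use the Cauchy--Schwarz inequality and \eqref{eq:theta}. As $\varphi(1)\leq2$, the result is
\begin{equation}\label{eq:main}
|b_Y(\beta_\bs,\beta_\bt)|\leq(2D)^{1/2}L^{4j}\|\widetilde Z\|^{n/2}.
\end{equation}

Combining \eqref{eq:lower}, \eqref{eq:error} and \eqref{eq:main}, and recalling that $81\kappa=1/3$,
\[\tfrac1{16}(1-16\varepsilon)^n\leq4(CD)^{1/2}3^{-j}+(2D)^{1/2}(81L^4)^j\|\widetilde Z\|^{n/2}.\]
Define $\vartheta$ by $3^{-\vartheta}=(1-16\varepsilon)^2$, and take $j=\lceil\vartheta n\rceil$. Then $D$ grows polynomially in $n$, and the first term on the right is negligible compared with the left side. Taking $n$-th roots gives $1-16\varepsilon\leq(81L^4)^\vartheta\|\widetilde Z\|^{1/2}$. Thus
\[\|\widetilde Z\|\geq(1-16\varepsilon)^{2+4\log_3(81L^4)}\geq1-C_1\varepsilon,\]
where $C_1=32+64\log_3(81L^4)$ does not depend on the system.
\end{proof}

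\noindent\textbf{Step 3: a limit state.}
For any system $\bx$, put $c=\sum_k(y_k^*y_k+y_ky_k^*)$ and
\[\mathcal D(\bx)=\tfrac14(c+c^J)-\operatorname{Re}Z(\bx).\]
Define $\widetilde{\mathcal D}(\bx)$ in the same way on $L^2(\widetilde N)$. Put
\[d(\bx)=\langle\mathcal D(\bx)\eta,\eta\rangle=\sum_k\|y_k\|_2^2-\sum_i\langle x_ix_i^J\eta,\eta\rangle .\]
For small $t>0$, form the direct sum of $\bx$ and its adjoint, and multiply all the $y_k$ by $\sqrt t$. Add the system with the single element $y=1-tc/2-t^2\|c\|^2$, whose coefficient and weight are $1$. The result is normalized. Its operators are $1-2t\mathcal D(\bx)+O(t^2)$ and $1-2t\widetilde{\mathcal D}(\bx)+O(t^2)$, and they are self-adjoint. Letting $t\to0$ in Claim 1, we find that the bottom of the spectrum of $\widetilde{\mathcal D}(\bx)$ is at most $C_1d(\bx)$.

The operators $\widetilde{\mathcal D}(\bx)-C_1d(\bx)$ thus form a convex cone that contains no positive invertible element. By the Hahn--Banach theorem, there is a state $\Omega$ on $B(L^2(\widetilde N))$ with
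\[\Omega(\widetilde{\mathcal D}(\bx))\leq C_1d(\bx)\quad\text{for all systems }\bx .\]
Since $\widetilde{\mathcal D}(\bx)$ commutes with $J$, we may assume that $\Omega(JT^*J)=\Omega(T)$ for all $T$. We pass to the GNS representation of $\Omega$, with cyclic vector $\zeta$, and keep the same notation for operators. Then $2\Omega(\widetilde{\mathcal D}(\bx))$ is the sum of the three numbers
\begin{gather*}
\sum_k\|y_k\zeta\|^2-\sum_i\|t_ix_i\zeta\|^2,\qquad
\sum_k\|y_k^*\zeta\|^2-\sum_i\|t_i^{-1}(x_i^*)^J\zeta\|^2,\\
\sum_i\|t_ix_i\zeta-t_i^{-1}(x_i^*)^J\zeta\|^2 .
\end{gather*}
All three are nonnegative, by \eqref{eq:system}. So each is at most $C_2^2\,d(\bx)$, where $C_2^2=2C_1$. We apply this to four kinds of systems.

\smallskip
(i) Take a single $y\in M_0$, with coefficient $0$. We get $\|y\zeta\|\leq C_2\|y\|_2$. Hence $y\mapsto y\zeta$ extends to a bounded map $\iota$ on $L^2(M)$, which is left $M_0$-linear.

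\smallskip
(ii) Take $y=1$, $z=h$ and $t=1$. By \eqref{eq:eta} we have $d(\bx)=0$, so $\bar h\bar h^J\zeta=\zeta$.

\smallskip
(iii) Let $a\in\mathcal U(A)$. Take $y_1=1$, $y_2=y$, $z_{11}=1/\sqrt2$, $z_{12}=a/\sqrt2$ and $t_1=1$. The first of the three numbers is $\frac12\|\zeta-y\bar a\zeta\|^2$. By \eqref{eq:eta}, $d(\bx)\to0$ when $y$ tends to $a$ in $\|\cdot\|_2$ within the unit ball of $M_0$. Hence $\iota(a)=\bar a^*\zeta$. By linearity this holds for all $a\in A$.

\smallskip
(iv) Let $X=\sum_ky_k\bar z_k$ with $y_k\in M_0$ and $z_k\in M$. Suppose that $\sum\theta_{z_k}\leq\alpha$ and $\sum\theta'_{z_k}\leq\beta$, with $\alpha,\beta>0$. Then
\begin{equation}\label{eq:dagger}
\|\alpha^{-1/2}X\zeta-\beta^{-1/2}(X^*)^J\zeta\|^2\leq C_2^2\Big(\sum_k\|y_k\|_2^2-\frac{\langle XX^J\eta,\eta\rangle}{(\alpha\beta)^{1/2}}\Big).
\end{equation}
To see this, we may slightly increase $\alpha$ and $\beta$. For $1\leq i,i'\leq m$, put
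\[z_{(i,i'),k}=(\alpha\beta)^{-1/4}m^{-1}h^iz_kh^{i'},\qquad t_{(i,i')}=(\beta/\alpha)^{1/4}.\]
By \eqref{eq:gram} and \eqref{eq:powers}, this is a system when $m$ is large. Since $\bar h\bar h^J$ fixes both $\eta$ and $\zeta$, the powers of $h$ drop out of $d(\bx)$ and of the third number. This leaves \eqref{eq:dagger}.

\smallskip\noindent\textbf{Step 4: centrality.}
Let $\mathcal Q$ be the commutant of $\overline\cE\cup\fA^J$ in the GNS representation. It contains $M_0$. By (ii), \eqref{eq:powers} and (iii), for $T\in\mathcal Q$ and $z\in M$ we have
\begin{equation}\label{eq:factor}
\langle T\bar z^*\zeta,\zeta\rangle=\langle T\iota(E_A(z)),\zeta\rangle=\langle T\zeta,\iota(E_A(z)^*)\rangle .
\end{equation}
Also $\|\bar z\zeta\|=\|\iota(E_A(z^*z)^{1/2})\|\leq C_2\|z\|_2$, for the same reasons.

\smallskip\noindent\textbf{Claim 2.} \emph{For $T\in\mathcal Q$ and $y\in M_0$, we have $\langle Ty\zeta,\zeta\rangle=\langle yT\zeta,\zeta\rangle$.}

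\begin{proof}[Proof of Claim 2]
Assume $\|T\|\leq1$. Define $a_T,b_T\in L^2(M)$ by
\[\langle y,a_T\rangle=\langle T\iota(y),\zeta\rangle,\qquad\langle y,b_T\rangle=\langle T\zeta,\iota(y^*)\rangle .\]
We must show that $a_T=b_T$. Let $p\neq0$, $\lambda$, $\varepsilon$, $(z_k)$, $\Phi$ and $\Phi'$ be as in Lemma \ref{lem:frame}. Put $\beta=(1+2\varepsilon)\lambda$ and $X_0=\sum z_k\bar z_k\in N$.

We first bound $\langle X_0X_0^J\eta,\eta\rangle$ from below. Regard $p$ as a vector in $L^2(\langle M,e_A\rangle)=L^2(M)\otimes_AL^2(M)\subseteq H$, and put $f(x)=\langle x\xi,p\rangle$. Then $f(y\bar z)=\langle py,E_M(z)\rangle$. It follows that $\overline{f(x)}=\langle x^*\xi,J_MpJ_M\rangle$, where $J_M$ is the conjugation on $L^2(M)$. The two vectors have squared norms $\Tr(p)$ and $\Tr'(p)\leq\lambda^{-1}\Tr(p)$. By Lemma \ref{lem:gm},
\[\langle X_0X_0^J\eta,\eta\rangle\geq\lambda^{1/2}\,\frac{f(X_0)^2}{\Tr(p)}=\lambda^{1/2}\,\frac{\Tr(p\Phi)^2}{\Tr(p)}.\]
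Moreover, $\sum\|z_k\|_2^2=\Tr(\Phi)$, and $(1+2\varepsilon)^{-1/2}>1-\varepsilon$. Take $\Phi$ close enough to $p$. Then take $X=\sum y_k\bar z_k$, with $y_k\in M_0$ bounded and close enough to $z_k$. The right side of \eqref{eq:dagger}, with $\alpha=1$, is then at most $\rho^2:=C_2^2\,\varepsilon\Tr(p)$. The same bound applies to $X^*$, with $\alpha$ and $\beta$ exchanged. So
\[\|X\zeta-\beta^{-1/2}(X^*)^J\zeta\|\leq\rho,\qquad\|\beta^{-1/2}X^*\zeta-X^J\zeta\|\leq\rho .\]

Let $w\in M$ and $T_1=T\bar w^*$. This operator commutes with $\fA^J$, and both $T_1\zeta$ and $T_1^*\zeta$ have norm at most $C_2\|w\|_2$. Since $\langle T_1(X^*)^J\zeta,\zeta\rangle=\langle T_1\zeta,X^J\zeta\rangle$, we get
\[|\langle T_1X\zeta,\zeta\rangle-\beta^{-1}\langle XT_1\zeta,\zeta\rangle|\leq C_2\rho(1+\beta^{-1/2})\|w\|_2 .\]
By \eqref{eq:factor}, the two inner products are
\[\sum_k\langle y_kE_A(z_k^*w),a_T\rangle\quad\text{and}\quad\sum_k\langle E_A(wz_k^*)y_k,b_T\rangle .\]
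As $y_k\to z_k$, they tend to $\langle\Phi w,a_T\rangle$ and $\langle\Phi'w,b_T\rangle$. Since $w$ is arbitrary,
\[\|\Phi a_T-\beta^{-1}\Phi'b_T\|_2\leq C_2\rho(1+\beta^{-1/2}).\]
Now let $\Phi\to p$ and $\Phi'\to\delta p$. These operators are uniformly bounded, so the convergence is strong. As $\|p-\beta^{-1}\delta p\|\leq2\varepsilon$, we obtain
\begin{equation}\label{eq:piece}
\|p(a_T-b_T)\|_2\leq2\varepsilon\|pb_T\|_2+C_2^2(1+\lambda^{-1/2})(\varepsilon\Tr(p))^{1/2}.
\end{equation}

Let $p_0\in\cP$ be a projection of finite trace on which $\delta$ and $\delta^{-1}$ are bounded. Spectral projections of $\delta$ split it into finitely many orthogonal projections $p$ as above, with $\lambda$ bounded below independently of $\varepsilon$. Square \eqref{eq:piece} and sum over the pieces. This gives $\|p_0(a_T-b_T)\|_2^2=O(\varepsilon)$, hence $p_0a_T=p_0b_T$. The projections $p_0$ have supremum $1$, so $a_T=b_T$.
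\end{proof}

\noindent\textbf{Step 5: conclusion.}
The action of $\ell^\infty(\Gamma)=C(\beta\Gamma)$ in the GNS representation gives a regular projection valued measure $\Pi$ on $\beta\Gamma$. By \eqref{eq:grading}, for $x\in\fA_g$ and Borel $Y$,
\[x\Pi(Y)=\Pi(gY)x,\qquad x^J\Pi(Y)=\Pi(Yg^{-1})x^J .\]
If $Y$ is right invariant, then $\Pi(Y)\in\mathcal Q$. Claim 2 then shows that the measure $m=\langle\Pi(\cdot)\zeta,\zeta\rangle$ satisfies $m(gY)=m(Y)$. By (P), there is a finite $Y\subseteq\Gamma$ such that $\zeta_Y=\Pi(Y)\zeta$ satisfies $\|\zeta-\zeta_Y\|\leq1/4$.

Let $a\in\mathcal U(A)$, and let $y\in M_0$ be a contraction close to $a$. By (iii) we may assume that $\|y\bar a\zeta-\zeta\|\leq1/4$. Using (i), we get
\[\tfrac14\leq|\langle y\bar a\zeta_Y,\zeta_Y\rangle|\leq\sum_{g,g'\in Y}\|y_{g'g^{-1}}\zeta\|\leq C_2|Y|^2\,\|P_{YY^{-1}}y\|_2 .\]
Letting $y\to a$, we see that $\|P_{YY^{-1}}a\|_2$ is bounded below on $\mathcal U(A)$. Hence $A\prec_MB$.
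\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
The group $G$ lies in $GL_n(R_1)$ for a finitely generated domain $R_1$. Let $\mathbf G$ be its Zariski closure over an algebraic closure of the fraction field. Let $\bH$ be the adjoint quotient of $\mathbf G^\circ$ modulo its solvable radical. If $\bH$ is trivial, then $G$ is virtually solvable, $G=G_a$, and there is nothing to prove.

Otherwise, let $G_s$ be the intersection of $G$ with the kernel of $\mathbf G^\circ\to\bH$. This is a solvable normal subgroup of $G$, so $G_s\subseteq G_a$. The image $\Gamma_0$ of $G\cap\mathbf G^\circ$ has finite index in $\Gamma=G/G_s$ and is Zariski dense in $\bH$. The split form of $\bH$ and the map $\mathbf G^\circ\to\bH$ involve only finitely many coefficients. Hence $\Gamma_0$ has entries in a finitely generated domain, and Proposition \ref{prop:linear} applies to $\Gamma$.

The algebra $M$ is $\Gamma$-graded over $B=Q\rtimes G_s$, and $A$ is amenable relative to $B$. By Proposition \ref{prop:main}, $A\prec_MB$. Since $B\subseteq Q\rtimes G_a$, the theorem follows.
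\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $G_a$ is infinite, then $L(G_a)$ is diffuse, amenable and regular. If $G_a$ is finite, Popa's criterion shows that intertwining into $Q\rtimes G_a$ is the same as intertwining into $Q$. For $Q=\mathbb C$, this is impossible for a diffuse algebra, which proves (1). An infinite amenable commensurated subgroup of $\Lambda$ gives a diffuse amenable quasi-regular subalgebra of $L(\Lambda)$, which proves (2). For (3), take $Q=L^\infty(X)$. The last assertion follows because two Cartan subalgebras of a II$_1$ factor are unitarily conjugate as soon as one intertwines into the other \cite[Theorem A.1]{popabetti}.
\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

Proposition \ref{prop:main} is stated for graded algebras. So Theorem \ref{thm} holds, with the same proof, for cocycle crossed products and for twisted group von Neumann algebras.

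The symmetric enveloping algebra of an extremal finite index subfactor of the hyperfinite II$_1$ factor contains a quasi-regular hyperfinite subfactor \cite{popa99}. By Corollary \ref{cor}, it is therefore never isomorphic to $L(PSL_n(\Z))$.

The proof uses that the matrix entries of $G$ lie in a finitely generated ring, both for (M) and for (P). It does not cover arbitrary countable linear groups.

\begin{question}
Does $L(SL_3(\mathbb Q))$ have a diffuse amenable quasi-regular subalgebra?
\end{question}

The amenable invariant subalgebras found in \cite{jliu} are either trivial or commensurable with $L(\Z^2)$. Theorem \ref{thm} gives intertwining in one direction only.

\begin{question}
Let $A$ be a diffuse amenable quasi-regular subalgebra of $M=L(\Z^n\rtimes SL_n(\Z))$. Does $L(\Z^n)\prec_MA$ hold?
\end{question}

Finally, our method says nothing about nonamenable subalgebras. The next question is an operator algebraic form of the Margulis--Zimmer problem on commensurated subgroups.

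\begin{question}
Does every diffuse quasi-regular subfactor of $L(SL_3(\Z))$ have finite index?
\end{question}

\end{document}
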